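\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}
\begin{document}
\allowdisplaybreaks
\title[Sample covariance matrices and max-sliced distances]{Two-sided bounds for sample covariance matrices and max-sliced Wasserstein distances}
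\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine, up to universal constant factors, the expected operator norm error of the sample covariance matrix of an arbitrary probability measure on a Euclidean space with finite second moment. More generally, the expected norm of a centered sum of i.i.d.~self-adjoint matrices of bounded rank is comparable to the expected size of its largest summand plus the expected length of its longest column in the worst deterministic orthonormal basis. We also show that a large sample is accurate in the max-sliced 2-Wasserstein distance if and only if its covariance matrix is accurate. For every measure on a sphere, this gives a formula for the number of samples needed.
\end{abstract}
\maketitle

\section{Introduction}
Let $X,X_1,\ldots,X_n$ be independent random vectors in $\R^d$ with a common law $\mu$, where $0<\E\|X\|_2^2<\infty$, and put
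\[\mu_n=\frac1n\sum_{i=1}^n\delta_{X_i},\qquad\Sigma=\E XX^T,\qquad\Sigma_n=\frac1n\sum_{i=1}^nX_iX_i^T.\]
We call $\Sigma$ the covariance matrix whether or not $\mu$ is centered. In high dimension, $\mu_n$ is typically far from $\mu$ in the Wasserstein distance. One can still ask that the one-dimensional marginals of $\mu_n$ be close to those of $\mu$ in all directions at once. If only the second moments of the marginals are compared, the error is $\|\Sigma_n-\Sigma\|_{\op}$. If the marginals themselves are compared, a natural error is the max-sliced 2-Wasserstein distance
\[W_{2,1}(\mu,\mu_n)=\sup_{\|v\|_2=1}W_2(v_\#\mu,v_\#\mu_n),\]
where $v_\#\mu$ is the law of $\ip Xv$.

Both errors have mostly been studied through upper bounds that are sharp for the worst measure in some class. In this paper we fix one measure $\mu$, with no further assumptions, and ask how large the errors are for that measure. We write $a\asymp b$ when $ca\le b\le Ca$ for universal constants $c,C>0$, and $a\asymp_mb$ when the constants may depend on $m$.

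\subsection{Sample covariance matrices}
We begin with second moments.
\begin{problem}\label{prob1}
Given $\mu$ and $n$, find $\E\|\Sigma_n-\Sigma\|_{\op}$ up to a universal constant factor.
\end{problem}
Earlier results on this problem are of three kinds.
\begin{enumerate}
\item For centered Gaussian measures, it was solved by Koltchinskii and Lounici \cite{KL}.
\item Under tail or moment assumptions on the marginals, there are upper bounds with no factor $\ln d$ \cite{ALPT,SV,MP,Tik,AZ,JMSW}. Several of these are optimal over the class of measures considered, but they do not identify the error for a given member of the class.
\item For general $\mu$, Rudelson's inequality \cite{Rud} and its extensions \cite{Tro} give upper and lower bounds that differ by a logarithm of the dimension. The universality inequalities of \cite{BrvH} move the logarithms into terms that are often, but not always, of lower order.
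\end{enumerate}
The logarithm is sometimes needed. The uniform measure on the sphere of radius $\sqrt d$ requires about $d$ samples, while the uniform measure on the points $\pm\sqrt d\,e_j$ requires about $d\ln d$. In the second example, the sample has a small chance of failing in each of $d$ orthogonal directions. Our first main result says that this is the only way in which a logarithm can arise, and it computes how much of the logarithm is present.

Define
\[M=\E\max_{i\le n}\|X_i\|_2^2,\qquad\bar X=X1_{\{\|X\|_2^2\le2M\}},\qquad\sigma=\big\|n\,\E\,\|\bar X\|_2^2\,\bar X\bar X^T\big\|_{\op}^{1/2}.\]
For $p\ge1$ and a unit vector $u$, let
\[\varphi_p(u)=\inf\left\{t>0:\ n\,\E\left[\cosh\left(\frac{p\ip{\bar X}u^2}t\right)-1\right]\le p\right\}.\]
This is an Orlicz norm of the single real random variable $\ip{\bar X}u^2$, of the kind that describes $p$th moments of independent sums \cite{Lat}. Finally, let
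\[\omega=\max_{1\le k\le d}\ \inf_{\codim F<k}\ \sup_{u\in F,\,\|u\|_2=1}\varphi_{\ln(ek)}(u),\]
where $F$ runs over linear subspaces of $\R^d$.
\begin{theorem}\label{thmcov}
For every probability measure $\mu$ on $\R^d$ with finite second moment and every $n\in\mathbb N$,
\[\E\|\Sigma_n-\Sigma\|_{\op}+\frac{\|\Sigma\|_{\op}}{\sqrt n}\asymp\frac{M+\sigma+\omega}n.\]
\end{theorem}
The term $\|\Sigma\|_{\op}/\sqrt n$ accounts for degenerate cases such as $\mu=\delta_x$, where $\Sigma_n=\Sigma$. The next form of the result has no such term, and it applies to all summands of bounded rank. For a random $d\times d$ matrix $S$, put
\[\col(S)=\sup_{u_1,\ldots,u_d}\E\max_{j\le d}\|Su_j\|_2,\]
where the supremum is over all deterministic orthonormal bases of $\R^d$.
\begin{theorem}\label{thmcol}
Let $Z_1,\ldots,Z_n$ be i.i.d.~integrable self-adjoint $d\times d$ random matrices of rank at most $m$, and let $S=\sum_{i=1}^n(Z_i-\E Z_i)$. Then
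\[\E\|S\|_{\op}\asymp_m\E\max_{i\le n}\|Z_i-\E Z_i\|_{\op}+\col(S).\]
\end{theorem}
With $Z_i=X_iX_i^T$, this settles Problem \ref{prob1}. Apart from the contribution of the largest summand, the error can be detected by $d$ vectors chosen before the sample is drawn, whereas a net argument uses exponentially many.

The closest earlier results compare the norm of a matrix with \emph{independent entries} to the length of its longest row or column. This was done by Seginer \cite{Seg} for i.i.d.~entries, and by Lata{\l}a, van Handel and Youssef \cite{LvHY}, building on \cite{BvH}, for Gaussian entries with arbitrary variances. Those proofs work in the coordinate basis. In our setting no basis is distinguished and the entries may be arbitrarily dependent. Our proof also gives the following.
\begin{corollary}\label{corgauss}
Let $A_1,\ldots,A_n$ be fixed self-adjoint $d\times d$ matrices of rank at most $m$ and let $g_1,\ldots,g_n$ be independent standard Gaussian random variables. Put
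\[\sigma_k=\inf_{\codim F<k}\ \sup_{\substack{u,v\in F\\\|u\|_2=\|v\|_2=1}}\Big(\sum_{i=1}^n\ip{A_iu}v^2\Big)^{1/2}.\]
Then
\[\E\Big\|\sum_{i=1}^ng_iA_i\Big\|_{\op}\asymp_m\Big\|\sum_{i=1}^nA_i^2\Big\|_{\op}^{1/2}+\max_{1\le k\le d}\sigma_k\sqrt{\ln(ek)}.\]
\end{corollary}
\begin{remark}
Independent entries correspond to $m=2$, and taking coordinate subspaces for $F$ recovers the operator norm bound of \cite{LvHY}. Without a restriction on the rank, the upper bound in Corollary \ref{corgauss} is false \cite[Section 8.1]{BBvH}.
\end{remark}

\subsection{Max-sliced 2-Wasserstein distance}
The natural scale for $W_{2,1}(\mu,\mu_n)$ is $W_{2,1}(\mu,\delta_0)=\|\Sigma\|_{\op}^{1/2}$. The following question was posed by Boedihardjo \cite[Problem 2]{Boe}.
\begin{problem}\label{prob2}
Given $\mu$, how large must $n$ be for $\E W_{2,1}(\mu,\mu_n)$ to be small compared with $\|\Sigma\|_{\op}^{1/2}$?
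\end{problem}
For a symmetric $\mu$ with $\|X\|_2\le r$ and $\|\Sigma\|_{\op}=1$, he proved \cite[Theorem 1.4]{Boe} that
\begin{equation}\label{boe}
\E\left[W_{2,1}\Big(\mu,\frac1{2n}\sum_{i=1}^n(\delta_{X_i}+\delta_{-X_i})\Big)^2\right]\le C\left(\frac{r^2\ln n}n+\sqrt{\frac{r^2\ln n}n}\,\right).
\end{equation}
Bartl and Mendelson \cite{BM} considered centered isotropic measures whose marginals have bounded $q$th moments for some $q>4$. They showed that, with high probability, $W_{2,1}(\mu,\mu_n)^2$ is at most a constant times $\|\Sigma_n-\Sigma\|_{\op}+\sqrt{d/n}$. For $q=4$ their bound has an extra logarithmic factor. Other upper bounds for max-sliced distances are given in \cite{Nie,HRW,BM2}.

Our second main result compares the two errors for every measure.
\begin{theorem}\label{thmw}
Let $\mu$ have finite second moment, and put $\delta=\E\|\Sigma_n-\Sigma\|_{\op}/\|\Sigma\|_{\op}$. Then
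\begin{align*}
\frac19\min(\delta,\delta^2)\le\frac{\E[W_{2,1}(\mu,\mu_n)^2]}{\|\Sigma\|_{\op}}&\le C\left(\delta+\sqrt{\frac M{n\|\Sigma\|_{\op}}}\,\right)\\&\le C\left(\delta+\sqrt{2\delta+\frac1n}\,\right),
\end{align*}
where $C$ is a universal constant.
\end{theorem}
Together with Theorem \ref{thmcov}, this answers Problem \ref{prob2} in mean square. Along any sequence of dimensions, measures and sample sizes $n\to\infty$,
\[\frac{\E[W_{2,1}(\mu,\mu_n)^2]}{\|\Sigma\|_{\op}}\to0\quad\text{if and only if}\quad\frac{M+\sigma+\omega}{n\|\Sigma\|_{\op}}\to0.\]
\begin{remark}
Theorem \ref{thmw} does not determine $\E[W_{2,1}(\mu,\mu_n)^2]$ up to a constant, and both ends of the chain occur already for $d=1$. The upper bound has the right order for the uniform measure on $\{-1,1\}$, and the lower bound has the right order for the uniform measure on $[-1,1]$.
\end{remark}
For bounded measures the answer is a single number. Normalize $\|\Sigma\|_{\op}=1$ and suppose that $\|X\|_2\le r$. For a unit vector $u$ and $1\le k\le d$, let
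\begin{align*}
\lambda(u)&=\inf\left\{\lambda>0:\ \lambda\,\E\big[\cosh\big(\ip Xu^2/\lambda\big)-1\big]\le1\right\},\\
\lambda_k&=\inf_{\codim F<k}\ \sup_{u\in F,\,\|u\|_2=1}\lambda(u),
\end{align*}
and define
\[N=r^2+\max_{1\le k\le d}\lambda_k\ln(ek).\]
\begin{theorem}\label{thmN}
Suppose that $\|\Sigma\|_{\op}=1$ and $\|X\|_2\le r$ almost surely. There are universal constants $c,C>0$ such that the following hold.
\begin{enumerate}[(i)]
\item For every $n$,
\[\E\|\Sigma_n-\Sigma\|_{\op}+\E[W_{2,1}(\mu,\mu_n)^2]\le C\left(\frac Nn+\sqrt{\frac Nn}\,\right).\]
\item If $\E W_{2,1}(\mu,\mu_n)\le1$ and $n\ge r^2/4$, then $n\ge cN$. When $\|X\|_2=r$ almost surely, the assumption $n\ge r^2/4$ can be omitted.
\end{enumerate}
\end{theorem}
Thus, for every measure on a sphere centered at the origin and every $0<\epsilon\le1$, the number of samples needed for relative error $\epsilon$ in Problem \ref{prob2} lies between $cN$ and $C\epsilon^{-4}N$. The number $N$ is usually easy to estimate.
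\begin{proposition}\label{propN}
In the setting of Theorem \ref{thmN}:
\begin{enumerate}[(i)]
\item We always have $N\le Cr^2\ln(er^2)$.
\item If $q>2$ and $\E|\ip Xu|^q\le L$ for all unit vectors $u$, then $N\le C(q,L)\,r^2$.
\item Let $d\ge2$, $r=\sqrt d$ and $1/d\le\eta\le1$. Suppose that $X$ is uniform on $\{\pm\sqrt d\,e_j:j\le d\}$ with probability $\eta$, and uniform on the sphere of radius $\sqrt d$ otherwise. Then $N\asymp d\ln d/\ln(2/\eta)$.
\end{enumerate}
\end{proposition}
By (i), the bound (\ref{boe}) holds for $\mu_n$ itself, without symmetry, and with $\ln(er^2)$ in place of $\ln n$. By (ii), for isotropic measures with $r=O(\sqrt d)$, the rate $(d/n)^{1/4}$ of \cite{BM} holds in expectation for $n\ge d$ as soon as $q>2$. By (iii), every sample complexity between $d$ and $d\ln d$ occurs.

\subsection{Some definitions}
The letters $c,C$ stand for positive universal constants and $C_m$ for a constant depending only on $m$. Their values may change from line to line. All matrices are real. The set of self-adjoint $d\times d$ matrices of rank at most $m$ is $\Sym_m$, the Hilbert--Schmidt norm is $\|\,\|_{\HS}$, and $\preceq$ is the positive semidefinite order. A measure or a random matrix is \emph{symmetric} if it is invariant (in law) under multiplication by $-1$. The variables $\epsilon_1,\ldots,\epsilon_n$ are independent uniform signs, independent of the sample. Standard facts on sums of independent random vectors, such as symmetrization and L\'evy's inequality, can be found in \cite{LT}.

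{\bf Poisson integrals:} Let $\nu$ be a finite measure with bounded support on a space of matrices, and let $\Pi$ be a Poisson point process with intensity $\nu$. For a bounded Borel function $B$ on the support of $\nu$, with scalar, vector or matrix values, put
\[\mathcal I(B)=\sum_{z\in\Pi}B(z)-\int B\,d\nu.\]
We use the formula $\ln\E\exp\sum_{z\in\Pi}B(z)=\int(e^B-1)\,d\nu$ for scalar $B$, and the Poincar\'e inequality \cite[Theorem 18.7]{LP}, which says that for bounded measurable $\Psi$,
\begin{equation}\label{poincare}
\Var\Psi(\Pi)\le\E\int\big(\Psi(\Pi+\delta_z)-\Psi(\Pi)\big)^2\,d\nu(z).
\end{equation}

{\bf Fock space:} For a list $J=(z_1,\ldots,z_k)$ of length $|J|=k\ge0$, let $J+z$ be the list with $z$ appended, and let $J\setminus j$ be the list with the $j$th entry deleted. Functions of lists are always Borel and invariant under reordering. Write
\[\int f(J)\,dJ=\sum_{k\ge0}\frac1{k!}\int f(z_1,\ldots,z_k)\,d\nu^{\otimes k}.\]
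Directly from this definition,
\begin{equation}\label{mecke}
\int\sum_{j=1}^{|J|}h(z_j,J\setminus j)\,dJ=\iint h(z,J)\,d\nu(z)\,dJ.
\end{equation}
Let $f$ be a bounded $\R^d$-valued function of lists that vanishes on all sufficiently long lists. Put $\mathcal Uf=\sum_k\mathcal I_k(f_k)/k!$, where $f_k$ is the restriction of $f$ to lists of length $k$ and $\mathcal I_k$ is the $k$-fold Wiener--It\^o integral with respect to $\Pi$. In particular $\mathcal I_1=\mathcal I$. The isometry and the product formula for these integrals (\cite{Kab,Last}, \cite[Chapter 12]{LP}) state that, for a bounded matrix-valued function $A$,
\begin{equation}\label{fock}
\E\|\mathcal Uf\|_2^2=\int\|f(J)\|_2^2\,dJ,\qquad\mathcal I(A)\,\mathcal Uf=\mathcal U(T_+f+T_0f+T_-f),
\end{equation}
where, with $A_J=\sum_jA(z_j)$,
\begin{gather*}
T_+f(J)=\sum_jA(z_j)f(J\setminus j),\qquad T_0f(J)=A_Jf(J),\\
T_-f(J)=\int A(z)f(J+z)\,d\nu(z).
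\end{gather*}

\subsection{Organization of this paper}
Section 2 contains the proofs of Theorem \ref{thmcov}, Theorem \ref{thmcol} and Corollary \ref{corgauss}. All three follow from two estimates for Poisson sums, Propositions \ref{upper} and \ref{lower}.

Section 3 begins with the proof of Theorem \ref{thmw}, which is independent of Section 2. We then deduce Theorem \ref{thmN} and prove Proposition \ref{propN}.

\section{Sample covariance matrices}
We first work with a Poisson number of summands. The main step is Proposition \ref{moment}, which bounds a high power of the random matrix using only information about fixed vectors. By (\ref{fock}), the $p$th power only involves lists of at most $p+1$ summands, and their ranges span a space of dimension $O(mp)$, whatever $d$ is. We use this twice. Lemma \ref{domination} controls $T_+$ by a quadratic form that does not depend on the summand being added. Lemma \ref{weights} constructs weights that pay for the rare lists on which $T_0$ is large. We then apply the moment bound with increasing $p$ along a decreasing sequence of subspaces. For the converse, we show that large deviations in orthogonal directions are only weakly correlated.

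Operators on Fock spaces are also used to prove matrix concentration inequalities in the recent work \cite{BKNPW}. The decomposition into blocks of rapidly growing dimension is inspired by \cite{LvHY}. The matrix in the next lemma is a regularized form of Tyler's scatter matrix \cite{Tyl}.

\begin{lemma}\label{domination}
To every list $J=(A_1,\ldots,A_k)$ in $\Sym_m$, one can assign a matrix $G_J$, measurably and independently of the order, such that
\begin{enumerate}[(i)]
\item $G_J-mI$ is positive semidefinite and has trace at most $mk$;
\item if $y_j$ lies in the range of $A_j$ for each $j$, then
\[\Big\|\sum_{j=1}^ky_j\Big\|_2^2\le3\sum_{j=1}^k\ip{G_{J\setminus j}\,y_j}{y_j}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Zero matrices in the list may be ignored. Let the columns of $U_j$ be an orthonormal basis of the range of $A_j$. On the cone of positive definite matrices, consider
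\[\Phi_J(G)=m\ln\det G+\sum_{j=1}^k\ln\det(U_j^TGU_j)-\Tr G.\]
This function is strictly concave and tends to $-\infty$ as $G$ leaves the compact subsets of the cone. Let $G_J$ be its unique maximizer, which depends continuously on the ranges. With $H_j=U_j(U_j^TG_JU_j)^{-1}U_j^T$, the equation $\nabla\Phi_J(G_J)=0$ reads
\begin{equation}\label{critical}
mG_J^{-1}+\sum_{j=1}^kH_j=I.
\end{equation}
Since $H_j\succeq0$, we get $G_J\succeq mI$. Since $\Tr(H_jG_J)$ is the rank of $A_j$, multiplying (\ref{critical}) by $G_J$ and taking traces proves (i).

Fix $j$ and write $G=G_{J\setminus j}$ and $G'=G_J$. The gradient of $\Phi_{J\setminus j}$ is $0$ at $G$ and $-H_j$ at $G'$. The function $\Phi_{J\setminus j}-m\ln\det$ is concave, so its gradient is monotone. Hence
\[-m\le-\Tr\big(H_j(G'-G)\big)\le m\Tr\big((G'^{-1}-G^{-1})(G'-G)\big)=-m\sum_{a=1}^d(s_a+s_a^{-1}-2),\]
where $s_a>0$ are the eigenvalues of $G^{-1}G'$. Every term of the last sum is nonnegative, so $s_a\le3$ for all $a$. That is, $G_J\preceq3G_{J\setminus j}$.

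Finally, for a unit vector $u$, the Cauchy--Schwarz inequality on the range of $A_j$ gives $\ip{y_j}u\le\ip{G_Jy_j}{y_j}^{1/2}\ip{H_ju}u^{1/2}$. By (\ref{critical}), $\sum_j\ip{H_ju}u\le1$. Therefore $\|\sum_jy_j\|_2^2\le\sum_j\ip{G_Jy_j}{y_j}$, and (ii) follows.
\end{proof}

Let $p\ge1$. We say that a Borel function $A$ on the support of $\nu$, with self-adjoint values, is \emph{$p$-small} if $\|A(z)\|_{\op}\le1$ for all $z$ and
\begin{equation}\label{small}
\int\big(e^{p\|Au\|_2^2}-1\big)\,d\nu\le p,\qquad\int\big(\cosh(p\ip{Au}v)-1\big)\,d\nu\le p
\end{equation}
whenever $\|u\|_2,\|v\|_2\le1$. The $p$-small functions form a convex set that is closed under $A\mapsto-A$. By convexity, a $p$-small function is also $q$-small for $1\le q\le p$. Once $A$ is fixed, $G_J$ denotes, for $J=(z_1,\ldots,z_k)$, the matrix that Lemma \ref{domination} assigns to $(A(z_1),\ldots,A(z_k))$.

\begin{lemma}\label{weights}
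Let $p\in\mathbb N$ and let $A$ be $p$-small with values in $\Sym_m$. For $q=p,\ldots,3p$ there are functions $w_q(J)\ge1$, bounded on lists of each given length, nondecreasing in $q$, and satisfying $w_q(J+z)\ge w_q(J)$, such that
\begin{enumerate}[(a)]
\item $w_{3p}(J)\le(C_m)^p$ if $|J|=1$;
\item $\|A_J\|_{\op}^2\,w_q(J)\le Cw_{q+2}(J)$ if $q\le3p-2$;
\item if $|J|\le p$ and $v\in\R^d$, then
\[\int\ip{G_JA(z)v}{A(z)v}\,w_q(J+z)\,d\nu(z)\le C_m\,w_q(J)\|v\|_2^2.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^d$ and let $\kappa=1/(32(m+3))$. Define
\[\Lambda_J(x)=\frac3\kappa+\frac1p\sum_j|\ip{A(z_j)x}x|,\qquad w_q(J)=\E\Lambda_J(g)^q.\]
The boundedness and monotonicity are clear. If $|J|=1$, diagonalizing $A(z_1)$ gives $\|\Lambda_J(g)\|_{L_{3p}}\le3/\kappa+m\|g_1^2\|_{L_{3p}}/p\le C_m$. This is (a).

For (b), diagonalize $A_J$ and apply Jensen's inequality to get
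\[w_q(J)^{1/q}\ge\frac1{2p}\big\|\ip{A_Jg}g-\Tr A_J\big\|_{L_q}\ge\frac{\|A_J\|_{\op}}{2p}\|g_1^2-1\|_{L_q}\ge c\|A_J\|_{\op},\]
where we used $\|g_1^2-1\|_{L_q}\ge cq\ge cp$. Since $w_{q+2}\ge w_q^{1+2/q}$, (b) follows.

For (c), assume $\|v\|_2=1$ and put $\theta(z)=\ip{G_JA(z)v}{A(z)v}$. For a unit vector $u$, put $h_u(z)=|\ip{A(z)u}u|+\|A(z)u\|_2^2\in[0,2]$. We claim that
\begin{equation}\label{theta}
\int\theta e^{ph_u/8}\,d\nu\le Cm.
\end{equation}
By Lemma \ref{domination}(i), $\theta/m$ is bounded by a convex combination of the functions $\|Av\|_2^2+p\ip{Av}{v'}^2$ with $\|v'\|_2=1$. Fix $v'$ and let
\[H=p\max\big\{\|Av\|_2^2,\ |\ip{Av}{v'}|,\ \|Au\|_2^2,\ |\ip{Au}u|\big\}.\]
Treating $H\le1$ and $H>1$ separately, we see that
\begin{align*}
p\big(\|Av\|_2^2+p\ip{Av}{v'}^2\big)e^{ph_u/8}&\le\big(p\|Av\|_2^2+H^2\big)e^{H/4}\\&\le Cp\|Av\|_2^2+C(\cosh H-1).
\end{align*}
By (\ref{small}), the right hand side has integral at most $Cp$. This proves (\ref{theta}).

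Let $V$ be the sum of the ranges of the $A(z_j)$, so that $\dim V\le mp$. Write $g=g'+g''$ with $g'\in V$ and $g''\in V^\perp$. These two vectors are independent, and $\Lambda_J(g)=\Lambda_J(g')$. Since $\Lambda_J\ge3/\kappa$ and $q\le3p$,
\[\Lambda_{J+z}(g)^q\le\Lambda_J(g')^q\exp\big(\kappa|\ip{A(z)g}g|\big).\]
Let $P_z$ be the orthogonal projection onto the range of $A(z)$, and write $g'=\|g'\|_2u$ with $u$ a unit vector. Using $2|\ip{A(z)g'}{g''}|\le\|A(z)g'\|_2^2+\|P_zg''\|_2^2$, we obtain
\begin{align*}
\kappa|\ip{A(z)g}g|&\le\kappa\|g'\|_2^2\,h_u(z)+2\kappa\|P_zg''\|_2^2\\
&\le\frac p8h_u(z)+\Big(2\kappa\|g'\|_2^2-\frac p4\Big)_++2\kappa\|P_zg''\|_2^2.
\end{align*}
We have $\E\exp(2\kappa\|P_zg''\|_2^2)\le(1-4\kappa)^{-m/2}\le2$. Integrating first in $g''$, and then in $z$ by (\ref{theta}), gives
\begin{equation}\label{tilt}
\int\theta(z)w_q(J+z)\,d\nu(z)\le Cm\,\E\Big[\Lambda_J(g')^q\big(1+e^{2\kappa\|g'\|_2^2-p/4}\big)\Big].
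\end{equation}
By a change of variables and the inequality $\Lambda_J(\sqrt2x)\le2\Lambda_J(x)$,
\[\E\big[\Lambda_J(g')^qe^{\|g'\|_2^2/4}\big]=2^{\dim V/2}\,\E\Lambda_J(\sqrt2g')^q\le e^{(m+3)p}w_q(J).\]
So by H\"older's inequality,
\[\E\big[\Lambda_J(g')^qe^{2\kappa\|g'\|_2^2}\big]\le e^{8\kappa(m+3)p}w_q(J)=e^{p/4}w_q(J).\]
Substituting this into (\ref{tilt}) proves (c).
\end{proof}

\begin{proposition}\label{moment}
Let $p\in\mathbb N$, let $A$ be $p$-small with values in $\Sym_m$, and let $B$ be a bounded Borel function with values in $\R^d$. Then
\[\E\|\mathcal I(A)^p\,\mathcal I(B)\|_2^2\le(C_m)^p\int\|B\|_2^2\,d\nu.\]
\end{proposition}
\begin{proof}
For a positive function $w$ of lists, write $\|f\|_w^2=\int\|f(J)\|_2^2w(J)\,dJ$. Since $w_q(J+z)\ge w_q(J)$, Lemma \ref{weights}(c) remains true with $1/w_q$ in place of $w_q$. Let $w$ be either $w_q$ or $1/w_q$, and let $f$ be bounded and vanish when $|J|>p$. By Lemma \ref{domination}(ii) and (\ref{mecke}),
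\[\|T_+f\|_w^2\le3\iint\ip{G_JA(z)f(J)}{A(z)f(J)}\,w(J+z)\,d\nu(z)\,dJ\le C_m\|f\|_w^2.\]
By (\ref{mecke}) again, $T_-$ is the adjoint of $T_+$ for the unweighted inner product. So with $h=w_qT_-f$,
\[\|T_-f\|_{w_q}^2=\int\ip f{T_+h}\,dJ\le C_m\|f\|_{w_q}\|h\|_{1/w_q}=C_m\|f\|_{w_q}\|T_-f\|_{w_q}.\]
Lemma \ref{weights}(b) gives $\|T_0f\|_{w_q}\le C\|f\|_{w_{q+2}}$. Hence $T=T_++T_0+T_-$ satisfies
\[\|Tf\|_{w_q}\le C_m\|f\|_{w_{q+2}},\qquad p\le q\le3p-2.\]
Now let $f$ equal $B$ on lists of length one and $0$ elsewhere. Then $T^jf$ vanishes when $|J|>j+1$, so the last inequality applies to $T^jf$ for $j<p$. By (\ref{fock}),
\[\E\|\mathcal I(A)^p\,\mathcal I(B)\|_2^2\le\|T^pf\|_{w_p}^2\le(C_m)^p\|f\|_{w_{3p}}^2.\]
Lemma \ref{weights}(a) completes the proof.
\end{proof}

In the next two propositions, $\nu$ is a finite symmetric measure on $\{z\in\Sym_m:\|z\|_{\op}\le R\}$, where $R>0$, and $Y=\sum_{z\in\Pi}z$. By symmetry, $\mathcal I(A)=A(Y)$ for every linear map $A$. Let $\tau(\nu)$ be the infimum of all $t>0$ with the following property: for each $k\in\mathbb N$ there is a subspace $F$ with $\codim F<k$ such that, with $p=\ln(ek)$,
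\begin{equation}\label{tau}
\int\big(e^{p\|zu\|_2^2/t^2}-1\big)\,d\nu(z)\le p,\qquad\int\Big(\cosh\frac{p\ip{zu}v}t-1\Big)\,d\nu(z)\le p
\end{equation}
for all $u,v\in F$ of norm at most $1$. For $k>d$ we always take $F=\{0\}$.

\begin{proposition}\label{upper}
$\E\|Y\|_{\op}\le C_m(R+\tau(\nu))$.
\end{proposition}
\begin{proof}
By scaling, assume that $R+\tau(\nu)=1$, so that $t=1$ has the property above. For $p\in\mathbb N$, let $F_p$ be the subspace associated with $k=\lceil e^{p-1}\rceil$, and let $Q_p$ be the orthogonal projection onto $F_1\cap\cdots\cap F_p$. Then $Q_1=I$, $Q_p=0$ for large $p$, and the projection $P_p=Q_p-Q_{p+1}$ has rank at most $e^p$. Put
\[A_p(z)=Q_pzQ_p,\qquad B_p=A_p-A_{p+1},\qquad Y_p=A_p(Y),\qquad D_p=B_p(Y).\]
Both $A_p$ and $A_{p+1}$ are $p$-small. Hence $B_p/2$ is $p$-small, with values in $\Sym_{2m}$. The case $k=1$ of (\ref{tau}) gives $\int\|zu\|_2^2\,d\nu\le1$ for all unit vectors $u$. Since $B_p(z)=P_pzQ_p+Q_{p+1}zP_p$, it follows that $\int\|B_p\|_{\HS}^2\,d\nu\le4e^p$. Applying Proposition \ref{moment} to each column of $B_p$, we find $L\ge1$, depending only on $m$, such that for all $p$,
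\[\E\|Y_{p+1}^pD_p\|_{\HS}\le(L/2)^p,\qquad\E\|D_p^{p+1}\|_{\HS}\le(L/2)^p.\]
Let $E_p$ be the spectral projection of $Y_{p+1}$ for the eigenvalues outside $[-L,L]$. Then $\|E_pD_p\|_{\op}\le L^{-p}\|Y_{p+1}^pD_p\|_{\op}$. Also $(x-L)_+\le L^{-p}x^{p+1}$ for $x\ge0$. Thus
\[\E\|E_pD_p\|_{\op}\le2^{-p},\qquad\E(\|D_p\|_{\op}-L)_+\le2^{-p}.\]
The matrix $Y_{p+1}+(I-E_p)D_p(I-E_p)$ commutes with $E_p$, so its norm is at most $\max(\|Y_{p+1}\|_{\op},L+\|D_p\|_{\op})$. It differs from $Y_p=Y_{p+1}+D_p$ by a matrix of norm at most $2\|E_pD_p\|_{\op}$. Therefore
\[\max(\|Y_p\|_{\op},2L)\le\max(\|Y_{p+1}\|_{\op},2L)+(\|D_p\|_{\op}-L)_++2\|E_pD_p\|_{\op}.\]
Taking expectations and summing over $p$ gives $\E\|Y\|_{\op}\le2L+3$.
\end{proof}

\begin{proposition}\label{lower}
$\tau(\nu)\le C_m(R+\col(Y))$.
\end{proposition}
\begin{proof}
By scaling, assume that $R+\col(Y)=\eta$, where $\eta\le1/4$ is a small number depending only on $m$. We show that $\tau(\nu)\le16$.

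Let $s^2=\|\int z^2\,d\nu\|_{\op}$ and choose a unit vector $u$ with $\E\|Yu\|_2^2=s^2$. Then
\[\E\|Yu\|_2^4\le3s^4+\int\|zu\|_2^4\,d\nu\le3s^4+R^2s^2.\]
If $s\ge R$, H\"older's inequality gives $s\le2\E\|Yu\|_2$. So $s\le2\eta$ in all cases.

We claim that for all orthonormal vectors $u_1,\ldots,u_k$,
\begin{equation}\label{count}
\sum_{j=1}^k\PP(\|Yu_j\|_2>1)\le e^{-4}\sqrt k.
\end{equation}
Choose a smooth radial function $\psi:\R^d\to[0,1]$ with $\psi(y)=0$ for $\|y\|_2\le1/2$, $\psi(y)=1$ for $\|y\|_2\ge1$, and $\|\nabla\psi\|_2,\|\nabla^2\psi\|_{\op}\le C$. Put $\Psi=\sum_j\psi(Yu_j)$ and $H=\sum_j\nabla\psi(Yu_j)u_j^T$, so that $\|H\|_{\HS}^2\le Ck$. By Taylor's formula, adding a point $z$ to $\Pi$ changes $\Psi$ by at most
\[|\Tr(zH)|+C\sum_j\|zu_j\|_2^2\le\sqrt m\,\|zH\|_{\HS}+C\sqrt m\,R\Big(\sum_j\|zu_j\|_2^2\Big)^{1/2},\]
because $z$ has rank at most $m$. So (\ref{poincare}) gives $\Var\Psi\le Cms^2k\le Cm\eta^2k$. By Markov's inequality, $\PP(\Psi=0)\ge1-2\eta\ge1/2$, and hence $(\E\Psi)^2\le2\Var\Psi$. This proves (\ref{count}) if $\eta$ is small enough.

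Fix $k\le d$ and put $q=1+\frac18\ln k$, so that $e^{-4q}=e^{-4}/\sqrt k$. Take a maximal orthonormal set of vectors $u$ with $\PP(\|Yu\|_2>1)>e^{-4q}$, and let $F$ be its orthogonal complement. By (\ref{count}), $\codim F<k$. Fix $u,v\in F$ of norm at most $1$. By maximality,
\[\PP(\|Yu\|_2>1)\le e^{-4q}.\]

We turn this into (\ref{tau}) by the usual stopping time argument. Let $(\xi_t)_{0\le t\le1}$ be a L\'evy process with jumps of norm at most $1$, and let $\xi^*=\sup_t\|\xi_t\|_2$. For $a>0$ and $l\in\mathbb N$, the strong Markov property gives $\PP(\xi^*>l(a+1))\le\PP(\xi^*>a)^l$. Consequently,
\begin{equation}\label{hj}
\PP(\xi^*>a)\le\tfrac12e^{-q}\quad\Longrightarrow\quad\E e^{q\xi^*/(a+1)}\le2e^q\le e^{2q}.
\end{equation}
Give the points of $\Pi$ independent uniform arrival times in $[0,1]$. For the process of partial sums of the vectors $zu$, L\'evy's inequality gives $\PP(\xi^*>1)\le2e^{-4q}$. For the process of partial sums of the numbers $\|zu\|_2^2$, we have $\PP(\xi^*>4)\le\frac{16}3e^{-4q}$. Indeed, by symmetry we may multiply the points by independent signs, and the Paley--Zygmund inequality shows that $\|Yu\|_2^2\ge\frac14\sum_{z\in\Pi}\|zu\|_2^2$ with probability at least $3/16$ over the signs. Since $q\ge1$, (\ref{hj}) applies to both processes, and it yields
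\[\int\big(e^{q\|zu\|_2^2/5}-1\big)\,d\nu\le2q,\qquad\int\Big(\cosh\frac{q\ip{zu}v}2-1\Big)\,d\nu\le2q.\]
As $p=\ln(ek)\le8q$, convexity now gives (\ref{tau}) with $t=16$.
\end{proof}

It remains to pass from a Poisson number of summands to a fixed number.
\begin{theorem}\label{iid}
Let $Z_1,\ldots,Z_n$ be i.i.d.~symmetric integrable random elements of $\Sym_m$ and let $S=\sum_iZ_i$. Let $R>0$ satisfy $R\ge2\E\max_i\|Z_i\|_{\op}$, and let $\nu$ be $n$ times the law of $Z_11_{\{\|Z_1\|_{\op}\le R\}}$. Then
\[R+\E\|S\|_{\op}\asymp_mR+\tau(\nu)\asymp_mR+\col(S).\]
\end{theorem}
\begin{proof}
Extend $(Z_i)$ to an infinite i.i.d.~sequence. Let $\|\,\|$ be any norm bounded by the operator norm, and put $a_k=\E\|\sum_{i\le k}Z_i1_{\{\|Z_i\|_{\op}\le R\}}\|$. By symmetry, $a_n\le\E\|S\|$. Since $\PP(\max_{i\le n}\|Z_i\|_{\op}\le R)\ge1/2$, considering the first $i$ with $\|Z_i\|_{\op}>R$ shows that
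\[\sum_{i=1}^n\E\big[\|Z_i\|_{\op}1_{\{\|Z_i\|_{\op}>R\}}\big]\le2\E\max_{i\le n}\|Z_i\|_{\op}\le R.\]
So $\E\|S\|\le a_n+R$. Next, $\E\|Y\|=\E a_{n'}$, where $n'$ is Poisson with mean $n$. The sequence $(a_k)$ is nondecreasing and subadditive, $\PP(n'\ge n)\ge1/2$, and $\E\lceil n'/n\rceil\le2$. Hence $a_n/2\le\E\|Y\|\le2a_n$, and so
\[\tfrac12\E\|Y\|\le\E\|S\|\le2\E\|Y\|+R.\]
Apply this to the operator norm and to the norms $z\mapsto\max_j\|zu_j\|_2$. With Propositions \ref{upper} and \ref{lower}, we get $\E\|S\|_{\op}\le C_m(R+\tau(\nu))$ and $\tau(\nu)\le C_m(R+\col(S))$. Finally, $\col(S)\le\E\|S\|_{\op}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcol}]
The lower bound holds because $\col(S)\le\E\|S\|_{\op}$ and
\begin{equation}\label{maxterm}
\E\max_i\|Z_i-\E Z_i\|_{\op}\le\E\Big\|\sum_i\epsilon_i(Z_i-\E Z_i)\Big\|_{\op}\le2\E\|S\|_{\op}.
\end{equation}
For the upper bound, we may assume that $Z_1$ is not constant. Let $(Z_i')$ be an independent copy of $(Z_i)$, and let $\widetilde S=\sum_i(Z_i-Z_i')$. Then $\E\|S\|\le\E\|\widetilde S\|\le2\E\|S\|$ for every norm. The summands of $\widetilde S$ are symmetric and lie in $\Sym_{2m}$, so Theorem \ref{iid} with $R=4\E\max_i\|Z_i-\E Z_i\|_{\op}$ gives the result.
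\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcov}]
Put $b_n=\E\|\sum_i\epsilon_iX_iX_i^T\|_{\op}$ and $\Delta=\E\|\Sigma_n-\Sigma\|_{\op}$. Symmetrization, Jensen's inequality and $\E|\sum_i\epsilon_i|\ge\sqrt{n/2}$ give
\begin{equation}\label{bn}
\max\Big(M,\ \frac{n\Delta}2,\ \sqrt{\frac n2}\,\|\Sigma\|_{\op}\Big)\le b_n\le2n\Delta+\sqrt n\,\|\Sigma\|_{\op}.
\end{equation}
So it suffices to prove the following for $R=2M$. For every $R\ge2M$, if $\sigma$ and $\omega$ are defined with $\bar X=X1_{\{\|X\|_2^2\le R\}}$, then
\begin{equation}\label{generalR}
R+b_n\asymp R+\sigma+\omega.
\end{equation}
By Theorem \ref{iid}, $R+b_n\asymp R+\tau(\nu)$, where $\nu$ is $n$ times the law of $\epsilon_1\bar X\bar X^T$. Taking $k=1$ in the first inequality of (\ref{tau}), and $u=v$ in the second, shows that $\tau(\nu)\ge\max(\sigma,\omega)$.

Conversely, let $t>3\max(R,\sigma,\omega)$, $k\le d$ and $p=\ln(ek)$. By the definition of $\omega$ and convexity, there is $F$ with $\codim F<k$ such that
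\[n\,\E\big[\cosh\big(p\ip{\bar X}u^2/t\big)-1\big]\le p/3\]
for all $u\in F$ of norm at most $1$. The second inequality of (\ref{tau}) follows from $2|\ip xu\ip xv|\le\ip xu^2+\ip xv^2$ and convexity. For the first, apply $e^a-1\le a+2(\cosh a-1)$ to $a=p\|\bar X\|_2^2\ip{\bar X}u^2/t^2\le p\ip{\bar X}u^2/t$. This bounds the integral by $p\sigma^2/t^2+2p/3\le p$. Hence $\tau(\nu)\le3\max(R,\sigma,\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgauss}]
Apply Propositions \ref{upper} and \ref{lower} to the measure $\nu_l=\frac l2\sum_i(\delta_{A_i/\sqrt l}+\delta_{-A_i/\sqrt l})$ and let $l\to\infty$. We may take $R\to0$. By the central limit theorem and boundedness in $L_2$, $\E\|Y\|_{\op}\to\E\|\sum_ig_iA_i\|_{\op}$. The integrals in (\ref{tau}) converge, uniformly in $u$ and $v$, to $pt^{-2}\sum_i\|A_iu\|_2^2$ and $\frac12p^2t^{-2}\sum_i\ip{A_iu}v^2$. So $\tau(\nu_l)$ tends to the larger of $\|\sum_iA_i^2\|_{\op}^{1/2}$ and $\max_k\sigma_k\sqrt{\ln(ek)/2}$.
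\end{proof}

\section{Max-sliced 2-Wasserstein distance}
The starting point, taken from \cite{Boe}, is to bound $W_2^2$ by a $W_1$ distance after a quadratic change of variable, and then to approximate the direction and the Lipschitz test function separately. There are two further difficulties. Without symmetry, the change of variable must be $t\mapsto t|t|$, and $\ip xv|\ip xv|$ is not a linear function of $xx^T$. Also, Gaussian symmetrization can lose a factor $\sqrt{\ln n}$, so we must work with random signs. We use the theorem of Bednorz and Lata{\l}a to approximate the squares $\ip{x_i}v^2$, and a martingale argument to recover the signs of the $\ip{x_i}v$.

Through Proposition \ref{signed}, a random vector means a function of $\epsilon=(\epsilon_1,\ldots,\epsilon_n)\in\{-1,1\}^n$. Products, inequalities and real functions act coordinatewise on $\R^n$, and $B_p$ is the unit ball of $\ell_p^n$. Fix $x_1,\ldots,x_n\in\R^d$, not all zero, and put
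\[\Gamma v=(\ip{x_i}v)_{i\le n},\qquad K=\{\Gamma v:\|v\|_2\le1\},\qquad b=\E\Big\|\sum_i\epsilon_ix_ix_i^T\Big\|_{\op}.\]

The theorem of Bednorz and Lata{\l}a \cite{BL}, combined with the majorizing measure theorem \cite{Tal}, says the following. For every bounded $T\subset\R^n$ there are sets $S_k\subset\R^n$, $k\ge0$, with $|S_k|\le2^{2^k}$, such that each $t\in T$ can be written as $t=t'+t''$ with
\begin{equation}\label{bl}
\|t'\|_1+\sum_{k\ge0}2^{k/2}\min_{s\in S_k}\|t''-s\|_2\le C\,\E\sup_{s\in T}\ip\epsilon s.
\end{equation}
We apply it to $T=\{yz:y,z\in K\}$, for which $\E\sup_{s\in T}\ip\epsilon s=b$.

We first need a chaining bound in the opposite direction. It is a form of chaining with truncation (compare \cite[Chapter 9]{Tal}), written with entropies as in \cite{AAV}.
\begin{lemma}\label{chain}
Let $\xi$ be a random vector in $\R^n$ with $\|\xi\|_2\le D$, where $D>0$. Suppose that for every $k\ge0$ there is a random vector $\xi_k$ taking at most $\exp(C_02^k)$ values such that $|\xi-\xi_k|\le\alpha+\beta_k$, where $\alpha,\beta_k\ge0$ are random vectors. Then
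\[\E\ip\epsilon\xi\le C\Big(D+\E\|\alpha\|_1+\E\sum_{k\ge0}2^{k/2}\|\beta_k\|_2\Big),\]
where $C$ depends only on $C_0$.
\end{lemma}
\begin{proof}
Assume that the right hand side is finite. Let $t_j=2^{-j}D$. For $j\ge1$, let $k_j$ be the least $k\ge0$ with $\|\beta_k\|_2\le2^{k/2}t_j$, and put $\zeta_j=\xi_{k_j}$. Put $\zeta_0=0$. Let $H_j$ be the Shannon entropy of $\zeta_j$ and let
\[L_j=\E\sum_{i=1}^n\min\big((\xi-\zeta_j)_i^2/t_j^2,\,1\big).\]
Then $H_0=0$ and $L_0\le1$. Give each possible value of $\xi_k$ the weight $2^{-k-1}\exp(-C_02^k)$. These weights sum to at most $1$, so Gibbs' inequality gives $H_j\le C\,\E2^{k_j}$ for $j\ge1$. Also
\[L_j\le2\,\E\sum_i\min(\alpha_i^2/t_j^2,1)+2\,\E2^{k_j}.\]
For $a\ge0$ we have $\sum_jt_j\min(a^2/t_j^2,1)\le4a$. If $k_j=k+1$, then $t_j<2^{-k/2}\|\beta_k\|_2$, and hence $\sum_{j\ge1}t_j2^{k_j}\le D+4\sum_k2^{k/2}\|\beta_k\|_2$. It is therefore enough to prove that
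\begin{equation}\label{rd}
\E\ip\epsilon\xi\le C\sum_{j\ge0}t_j(H_j+L_j).
\end{equation}

For $j\ge1$, let $d_j$ be $\zeta_j-\zeta_{j-1}$ with each coordinate clipped to $[-3t_j,3t_j]$. Fix a coordinate $i$, and let $l\ge1$ be the first index with $|(\xi-\zeta_l)_i|>t_l$. No clipping occurs in this coordinate before step $l$, so
\[\Big|\Big(\xi-\sum_jd_j\Big)_i\Big|\le t_{l-1}+3\sum_{j\ge l}t_j=8t_l.\]
If there is no such $l$, the left hand side is $0$. Thus $\E\|\xi-\sum_jd_j\|_1\le8\sum_jt_jL_j$.

Let $\pi$ be the law of $d_j$. Since $\E\exp(\ip\epsilon y-\|y\|_2^2/2)\le1$ for each fixed $y$, Jensen's inequality gives
\[\E\left[\frac{\ip\epsilon{d_j}}{t_j}-\frac{\|d_j\|_2^2}{2t_j^2}+\ln\pi(d_j)\right]\le\ln\sum_y\pi(y)\,\E\exp\left(\frac{\ip\epsilon y}{t_j}-\frac{\|y\|_2^2}{2t_j^2}\right)\le0.\]
The entropy of $d_j$ is at most $H_j+H_{j-1}$, and $\E\|d_j\|_2^2\le18t_j^2(L_j+L_{j-1})$. So $\E\ip\epsilon{d_j}\le t_j(H_j+H_{j-1}+9L_j+9L_{j-1})$, and (\ref{rd}) follows.
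\end{proof}

\begin{lemma}\label{cover}
For $k\ge0$, let $U_k=B_2+2^{-k/4}B_4$. The set $K$ can be partitioned into at most $2^{2^{k+1}}$ cells so that $y-z\in C\sqrt b\,U_k$ whenever $y$ and $z$ lie in the same cell.
\end{lemma}
\begin{proof}
Let $V_k=B_1+2^{-k/2}B_2$. Both $U_k$ and $V_k$ are convex, and when one of them contains $y$, it contains every $z$ with $|z|\le|y|$. By (\ref{bl}), $T$ is covered by $2^{2^k}$ translates of $CbV_k$. Partition $K$ according to the first translate that contains $y^2$. In each piece fix a point $y_0$, and partition the piece according to the first translate that contains $y_0y$. If $y$ and $z$ lie in the same final cell, then $y^2-y_0^2$, $z^2-y_0^2$ and $y_0(y-z)$ all belong to $CbV_k$. Now
\[|y-z|\le2|y_0|+|y^2-y_0^2|^{1/2}+|z^2-y_0^2|^{1/2}.\]
Multiplying by $|y-z|$ and using $st\le s^2/4+t^2$, we obtain
\[(y-z)^2\le4|y_0(y-z)|+2|y^2-y_0^2|+2|z^2-y_0^2|.\]
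So $(y-z)^2\in CbV_k$. Taking square roots gives $y-z\in C\sqrt b\,U_k$.
\end{proof}

Lemma \ref{cover} gives the right estimate at each scale. The next lemma uses the convexity of $K$ to make these estimates summable over all scales. It is an analogue, for random signs, of Talagrand's ellipsoid theorem \cite[Section 4.1]{Tal}.
\begin{lemma}\label{ellipsoid}
Let $y$ be a random vector with values in $K$. There are random vectors $\alpha$ and $y_k$, $k\ge0$, such that $y_k$ takes at most $2^{2^{k+3}}$ values and
\[\E\|\alpha\|_2^2+\E\sum_{k\ge0}2^{k/2}\|y-y_k-\alpha\|_4^2\le Cb.\]
\end{lemma}
\begin{proof}
Write $y=\Gamma v$ with $\|v\|_2\le1$. Let $h_k$ be the maximum of $\E\|\E[v|\mathcal P]\|_2^2$ over the partitions $\mathcal P$ of $\{-1,1\}^n$ into at most $2^{2^k}$ sets. The sequence $(h_k)$ is nondecreasing and lies in $[0,1]$. Choose a maximizer for each $k$, taking the partition into points when $k\ge n$. Let $\mathcal P_k$ be the common refinement of the maximizers for $0,\ldots,k$, and put $v_k=\E[v|\mathcal P_k]$. Then $|\mathcal P_k|\le2^{2^{k+1}}$ and $\E\|v_k\|_2^2\ge h_k$.

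We define refinements $\mathcal Q_k$ of $\mathcal P_k$ by downward induction, and write $w_k=\E[v|\mathcal Q_k]$. For $k\ge n$, let $\mathcal Q_k=\mathcal P_k$. Suppose that $k<n$ and $\mathcal Q_{k+1}$ has been defined. Let $\rho_k$ be the least positive multiple of $2^{-k}$ that is at least $\|w_{k+1}-v_k\|_2$. It takes at most $2^{k+1}$ values. Obtain $\mathcal Q_k$ by splitting $\mathcal P_k$ according to the value of $\rho_k$ and according to the cell of the $k$th partition of Lemma \ref{cover} that contains $\Gamma(w_{k+1}-v_k)/\rho_k$. Then $|\mathcal Q_k|\le2^{2^{k+3}}$. All these data are $\mathcal Q_{k+1}$-measurable, so $\mathcal Q_{k+1}$ refines $\mathcal Q_k$. Thus $(w_k)$ is a martingale, and $w_n=v$.

By orthogonality,
\[\E\|w_{k+1}-v_k\|_2^2=\E\|w_{k+1}\|_2^2-\E\|v_k\|_2^2\le h_{k+4}-h_k,\]
and hence $\sum_{k<n}\E\rho_k^2\le C$. On an atom of $\mathcal Q_k$, both $v_k$ and $\rho_k$ are constant, so any two values of $\Gamma w_{k+1}$ there differ by an element of $C\rho_k\sqrt b\,U_k$. Averaging over the atom, we can write $\Gamma(w_{k+1}-w_k)=\alpha_k+\beta_k$, where $\alpha_k,\beta_k$ are $\mathcal Q_{k+1}$-measurable and
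\[\|\alpha_k\|_2\le C\rho_k\sqrt b,\qquad\|\beta_k\|_4\le C2^{-k/4}\rho_k\sqrt b.\]
Subtracting from $\alpha_k$ and $\beta_k$ their conditional expectations given $\mathcal Q_k$ preserves their sum and at most doubles these bounds. So we may assume that $(\alpha_k)$ is a martingale difference sequence. Then $\alpha=\sum_{k<n}\alpha_k$ satisfies $\E\|\alpha\|_2^2\le Cb$.

Set $\beta_l=0$ and $\rho_l=0$ for $l\ge n$, and let $y_k=\Gamma w_0+\sum_{l<k}\beta_l$. This vector is $\mathcal Q_k$-measurable, and $y-y_k-\alpha=\sum_{l\ge k}\beta_l$. By the Cauchy--Schwarz inequality,
\[\sum_k2^{k/2}\|y-y_k-\alpha\|_4^2\le Cb\sum_k\Big(\sum_{l\ge k}2^{-(l-k)/4}\rho_l\Big)^2\le Cb\sum_l\rho_l^2.\]
Taking expectations completes the proof.
\end{proof}

Let $\mathcal L$ be the set of 1-Lipschitz functions $f:\R\to\R$ that vanish at $0$.
\begin{proposition}\label{signed}
Let $r=\max_i\|x_i\|_2$ and $a=\|\sum_ix_ix_i^T\|_{\op}^{1/2}$. Then
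\[\E\sup_{y\in K,\,f\in\mathcal L}\ \sum_{i=1}^n\epsilon_if(y_i|y_i|)\le C(b+ra).\]
\end{proposition}
\begin{proof}
For $f\in\mathcal L$, the function $t\mapsto f(t|t|)/t$, extended by $0$ at the origin, is 3-Lipschitz. By the standard covering bound for Lipschitz functions on an interval \cite[Chapter 5]{Wai}, there are sets $\mathcal L_k\subset\mathcal L$ with $|\mathcal L_k|\le\exp(C2^k)$ such that each $f\in\mathcal L$ has some $f_k\in\mathcal L_k$ with
\[|f(t|t|)-f_k(t|t|)|\le2^{-k}r|t|\qquad\text{for }|t|\le r.\]

Let $y\in K$ and $f\in\mathcal L$ be arbitrary functions of $\epsilon$, and put $\xi=f(y|y|)$. It suffices to bound $\E\ip\epsilon\xi$. Since $\|y\|_\infty\le r$ and $\|y\|_2\le a$, we have $\|\xi\|_2\le ra$. Write $y^2=t'+t''$ as in (\ref{bl}), and let $s_k\in S_k$ be nearest to $t''$. Take $\alpha$ and $y_k$ from Lemma \ref{ellipsoid}, and define
\[\xi_k=f_k\big(\sign(y_k)\,s_k\big),\]
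where $\sign(0)=1$. This vector takes at most $\exp(C2^k)$ values. In a coordinate where $y$ and $y_k$ have different signs, $|y|\le|y-y_k|$. Hence
\[\big|y|y|-\sign(y_k)s_k\big|\le|y^2-s_k|+2(y-y_k)^2,\]
and so
\[|\xi-\xi_k|\le\big(|t'|+4\alpha^2\big)+\big(|t''-s_k|+4(y-y_k-\alpha)^2+2^{-k}r|y|\big).\]
Apply Lemma \ref{chain} to this decomposition, with $D=ra$. By (\ref{bl}) and Lemma \ref{ellipsoid}, the resulting bound is at most $C(b+ra)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmw}]
By scaling, assume that $\|\Sigma\|_{\op}=1$. Write $W=W_{2,1}(\mu,\mu_n)$. For each unit vector $v$, the triangle inequality for $W_2$ gives
\begin{equation}\label{triangle}
\big|\ip{\Sigma_nv}v^{1/2}-\ip{\Sigma v}v^{1/2}\big|\le W.
\end{equation}
So $\|\Sigma_n-\Sigma\|_{\op}\le W^2+2W$, and $\delta\le\E W^2+2(\E W^2)^{1/2}$. This implies the first inequality.

For real $s,t$ we have $(s-t)^2\le2\big|s|s|-t|t|\big|$. Hence the squared $W_2$ distance between two measures on $\R$ is at most twice the $W_1$ distance between their images under the bijection $t\mapsto t|t|$. By Kantorovich--Rubinstein duality and symmetrization,
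\[\E W^2\le\frac4n\,\E\sup_{\|v\|_2\le1,\,f\in\mathcal L}\ \sum_{i=1}^n\epsilon_if\big(\ip{X_i}v|\ip{X_i}v|\big).\]
Apply Proposition \ref{signed} conditionally on the sample, and then the Cauchy--Schwarz inequality. With $b_n$ as in (\ref{bn}),
\[\E W^2\le\frac Cn\Big(b_n+\sqrt{Mn(1+\delta)}\Big)\le\frac Cn\big(b_n+\sqrt{Mn}+M+n\delta\big).\]
By (\ref{bn}), $1\le M\le b_n\le2n\delta+\sqrt n$. This proves the second inequality. The third holds because $M\le1+2n\delta$ by (\ref{maxterm}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}]
We use (\ref{generalR}) with $R=2r^2$, so that $\bar X=X$. We also use the inequality
\begin{equation}\label{cosh}
\cosh(\theta x)-1\le\theta^2(\cosh x-1),\qquad0\le\theta\le1.
\end{equation}

(i) Fix $k\le d$ and let $p=\ln(ek)$. Since $N/p>\lambda_k$, there is $F$ with $\codim F<k$ such that $\E[\cosh(p\ip Xu^2/N)-1]\le p/N$ for all unit vectors $u\in F$. Let $t=\max(N,\sqrt{nN})$. By (\ref{cosh}),
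\[n\,\E\big[\cosh(p\ip Xu^2/t)-1\big]\le\frac{nNp}{t^2}\le p.\]
So $\omega\le t$. Also $\sigma\le r\sqrt n$ and $r^2\le N$. Thus $b_n\le C(N+\sqrt{nN})$. Now (\ref{bn}) and Theorem \ref{thmw}, with $M\le r^2$, prove (i).

(ii) Let $Z=\|\sum_iX_iX_i^T\|_{\op}^{1/2}$. By (\ref{triangle}), $\E Z\le2\sqrt n$. If $\|X\|_2=r$ almost surely, then $Z\ge r$, so $n\ge r^2/4$ holds automatically. Let $Z^{(i)}$ be defined like $Z$ with the $i$th summand omitted, and let $v$ be a top unit eigenvector of $\Sigma_n$. When $Z>0$ we have $0\le Z-Z^{(i)}\le\ip{X_i}v^2/Z$, so $\sum_i(Z-Z^{(i)})^2\le r^2$. By the Efron--Stein inequality, $\Var Z\le r^2$. Therefore
\[b_n\le\E Z^2\le4n+r^2\le8n.\]
By (\ref{generalR}), $\omega<Ln$ for a universal constant $L\ge1$. So for each $k\le d$, with $p=\ln(ek)$, there is $F$ with $\codim F<k$ such that
\[\E\big[\cosh\big(p\ip Xu^2/(Ln)\big)-1\big]\le p/n\]
for all unit vectors $u\in F$. By (\ref{cosh}) with $\theta=1/L$, these vectors satisfy $\lambda(u)\le L^2n/p$. Hence $N\le(4+L^2)n$.
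\end{proof}

\begin{proof}[Proof of Proposition \ref{propN}]
Note that $1\le\Tr\Sigma\le r^2$. For a unit vector $u$, put $\theta(u)=\E\ip Xu^4/r^2\le\ip{\Sigma u}u$. Let $y>0$ and $\lambda=r^2/y$. Since $\cosh x-1\le x^2e^x$ for $x\ge0$,
\[\lambda\,\E\big[\cosh(\ip Xu^2/\lambda)-1\big]\le ye^y\theta(u)\le(e^{2y}-1)\theta(u).\]
Thus
\begin{equation}\label{lambda}
\lambda(u)\le\frac{2r^2}{\ln(1+1/\theta(u))},
\end{equation}
where the right hand side is $0$ if $\theta(u)=0$. If $u$ is orthogonal to the top $k-1$ eigenvectors of $\Sigma$, then $\theta(u)\le r^2/k$. For $k\ge r^4$ this is at most $k^{-1/2}$, and so $\lambda_k\ln(ek)\le Cr^2$. For $k<r^4$ we have $\ln(ek)\le2\ln(er^2)$. Then (i) follows from (\ref{lambda}) and $\theta(u)\le1$. For (ii), we may assume that $q\le4$. Then $\theta(u)\le Lr^{2-q}$, so $\ln(1+1/\theta(u))\ge c(q,L)\ln(er^2)$, and (ii) follows.

In (iii), $\Sigma=I$ and $\theta(u)\le\eta+3/d\le4\eta$, so (\ref{lambda}) gives the upper bound. For the lower bound, let $k=\lceil d/2\rceil$. The projection onto a subspace $F$ with $\codim F<k$ has trace at least $d/2$, so $F$ contains a unit vector $u$ with $u_j^2\ge1/2$ for some $j$. Every $\lambda>\lambda(u)$ then satisfies $\lambda\frac\eta d\big(\cosh\frac d{2\lambda}-1\big)\le1$. This forces $d/\lambda\le C\ln(2/\eta)$. Hence $\lambda_k\ge cd/\ln(2/\eta)$, which completes the proof.
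\end{proof}

\end{document}
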